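# Congruent Numbers, Milnor Invariants and Tate–Shafarevich Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cheng, Duncan and Mertens found a multiplicity in a moonshine module for the Mathieu group $M_{11}$ that obstructs congruent numbers. This multiplicity measures the Tate–Shafarevich group of the curve $y^2=x^3-n^2x$. We prove that these groups are almost always large: for every $B$, the odd part of the order exceeds $B$ for 100% of the square-free $n\equiv1,2,3 \bmod 8$. More precisely, the odd part is equidistributed among the squares of $2$-adic units. The proof is unconditional.

## 1 Introduction

In [CDM] Cheng, Duncan and Mertens construct a virtual graded $M_{11}$-module in which a certain multiplicity can be non-zero only at non-congruent numbers. The size of that multiplicity is governed by a Tate–Shafarevich group. In this work we show that these groups tend to infinity along a set of density one.

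### 1.1 Motivation

Let $\mathcal S$ be the set of positive square-free $n\equiv1,2,3\bmod8$. These are the $n$ for which $E_n:y^2=x^3-n^2x$ has root number $+1$. Set

$$\mathcal L(n):=\frac{16\,L(E_n,1)}{\Omega(E_n)\prod_pc_p(E_n)}.\tag{1.1.1}$$

If $\mathcal L(n)\ne0$ then $n$ is not congruent and $\mathcal L(n)=\#\text{Ш}(E_n)$, by work of Rubin [Ru] and Burungale–Flach [BF, Corollary 2]. In particular $\mathcal L(n)$ is the square of an integer. By work of Smith [Sm] and Burungale–Tian [BT] we have $\mathcal L(n)\neq0$ for almost all $n\in\mathcal S$.

So the obstruction of [CDM] is almost always present, and it remains to ask how large it is. For imaginary quadratic class numbers this is Gauss's question, and Heilbronn proved that $h(D)\to\infty$. We consider two counterparts.

1. Does $\#\text{Ш}(E_n)$ tend to infinity for almost all $n\in\mathcal S$? Is it even almost always greater than $1$?
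2. How is the odd part of $\#\text{Ш}(E_n)$ distributed?

Radziwiłł and Soundararajan [RS1] conjecture a log-normal law, under which $\#\text{Ш}(E_n)=n^{1/2+o(1)}$ for almost all $n\in\mathcal S$, and they prove the corresponding upper bound. Assuming the generalized Riemann hypothesis they obtain the lower bound for a quarter of the twists [RS2]. Very large values are known to occur in sparse sets (see e.g. [Hu]).

The $2$-part of $\text{Ш}(E_n)$ is understood [HB, Sm], but it is bounded in probability, and trivial with positive probability. The recent preprints [OA] announce Goldfeld's conjecture, and the Birch–Swinnerton-Dyer formula in Selmer corank at most one, for all elliptic curves over $\mathbb Q$. These statements do not bound $\text{Ш}$ from below, and we do not use them.

As far as we know, the first question was open even under the generalized Riemann hypothesis. Nor was it known unconditionally that the odd part is non-trivial for a positive proportion of $n\in\mathcal S$.

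### 1.2 Methods

No $2$-power Selmer group sees the odd part of $\text{Ш}(E_n)$. However, its order is a $2$-adic unit, and we study it as such.

We use elliptic units to write $\mathcal L(n)$ as an unknown unit times the determinant of a matrix indexed by the primes of $n$. The unknown unit is a character value of a single element of a group ring. So if $k+2$ primes of $n$ each vary over two values, its alternating sum over the resulting cube is divisible by $2^{k+2}$. The determinant is less regular. It is essentially the square of a Pfaffian, and it varies already at the digit $2^{k+1}$, by an amount that is a Frobenius symbol. The unknown unit therefore drops out, and the Chebotarev theorem shows that each binary digit of $\mathcal L(n)$ is unbiased given the earlier ones.

Several of these ideas come from earlier work.

- Grids of primes, and the control of one digit at a time by a Frobenius symbol, are due to Smith [Sm]. Our symbol is a form of his governing expansions.
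- The presentation of the Galois group is Koch's [Ko]. Its Alexander matrix and Milnor invariants are studied by Morishita [Mo].
- Congruences between $L$-values on a cube of twists go back to Zhao [Zh].
- The passage to an equivariant main conjecture follows Burns–Greither [BG] and Johnson-Leung–Kings [JLK].
- Alternating matrices are the model for $\text{Ш}$ proposed in [BKLPR].
- The first moment argument of § 3.4 is in the manner of [HB, SD].

The new step is to apply this circle of ideas to the unit part of an $L$-value.

### 1.3 Results

Write $\#\text{Ш}(E_n)^{\rm odd}$ for the odd part of the order. Being an odd square, it is $1$ modulo $8$. Our main result, Theorem 4.4.1, shows that there is no other $2$-adic constraint.

> For $j\ge3$ and $w\equiv1\bmod8$, the proportion of $n\in\mathcal S$ with $\#\text{Ш}(E_n)^{\rm odd}\equiv w\bmod 2^j$ is $2^{3-j}$. Consequently, for every $B$ we have $\#\text{Ш}(E_n)^{\rm odd}>B$ for 100% of $n\in\mathcal S$.

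This answers the first question of § 1.1, and answers the second $2$-adically. It follows that almost every one of these curves has a torsor of odd order that violates the Hasse principle, and that the multiplicities of [CDM] almost always have large odd part. We do not obtain the conjectured size $n^{1/2+o(1)}$, and we do not identify which odd primes occur.

### 1.4 Overview

We list notation in § 2. In § 3 we prepare the Galois-theoretic, Iwasawa-theoretic and analytic tools. We express $\mathcal L(n)$ as a determinant in § 4.1, compute its variation in § 4.2, prove equidistribution in § 4.3, and draw the consequences in § 4.4.

## 2 Notation

- $[m]$, $\chi_m$: the Kummer character of $\sqrt m$ with values in $\mathbb F_2$, and $\chi_m:=(-1)^{[m]}$.
- $[m,p]$: the Legendre symbol $(\frac mp)$ written additively, with $[p,p]:=0$.
- $\mathcal B$, $Y_i$, $r$, $Z$: a box and its parameters. See § 3.4.
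- $d$: the odd part of $n$.
- $\partial_\nu$: a Fox derivative. See § 3.1.
- $\epsilon$: the $2$-adic cyclotomic character.
- $\mu$: the symbol (3.5.1).
- $N$, $S$, $M$: the matrices of §§ 3.2 and 4.2.
- $\rho_n$: the action on the $2$-adic Tate module of $E_n$.
- $v_2$, $\omega$: the $2$-adic valuation, and the number of prime factors.

We fix embeddings of $\overline{\mathbb Q}$ in $\mathbb C$ and $\overline{\mathbb Q}_2$. Implied constants, and the small constants $c>0$, may depend on the fixed integers $h,j,k,v$.

## 3 Preparation

### 3.1 Presentations

Let $\Sigma$ be a finite set of odd primes, and let $\Gamma$ be the Galois group of the maximal pro-$2$ extension of $\mathbb Q$ unramified outside $\Sigma\cup\{2,\infty\}$. Let $\tau_\infty$ be complex conjugation. Let $\tau_2$ negate $\sqrt2$ and fix $\sqrt{-1}$ and all $\sqrt p$ with $p\in\Sigma$. For $p\in\Sigma$ let $\tau_p$ generate an inertia group, and let $\sigma_p$ be a Frobenius element of the same decomposition group that fixes $\sqrt p$.

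Let $\mathcal F$ be the free pro-$2$ group on the $\tau_\nu$, and lift the $\sigma_p$ to $\mathcal F$. A cocycle $\xi$ of $\mathcal F$ is freely determined by its values $t_\nu:=\xi(\tau_\nu)$. We have $\xi(w)=\sum_\nu(\partial_\nu w)t_\nu$, where $\partial_\nu w\in\mathbb Z_2[[\mathcal F]]$ is the Fox derivative.

The cohomology of $\Gamma$ is that of $\mathbb Z[1/2\Sigma]$ [NSW, (10.4.8)]. So $H^1(\Gamma,\mathbb F_2)$ has the basis $[-1],[2],[p]$, dual to the $\tau_\nu$. The local invariants at $\Sigma\cup\{\infty\}$ identify $H^2(\Gamma,\mathbb F_2)$ with $\mathbb F_2^{\#\Sigma+1}$. Hence $\Gamma$ has a minimal presentation with the relations

$$R_\infty=\tau_\infty^2,\qquad R_p=\sigma_p\tau_p\sigma_p^{-1}\tau_p^{-p}\quad(p\in\Sigma)$$

(cf. [Ko, Chapter 11]).

In degrees at least $3$ the cohomology is that of $\langle\tau_\infty\rangle$. By Nakayama's lemma we therefore obtain a minimal free resolution of $\mathbb Z_2$ from the presentation by continuing $R_\infty$ with the periodic resolution for $\langle\tau_\infty\rangle$. So if $\mathcal V$ is a compact $\Gamma$-module that is induced as a $\langle\tau_\infty\rangle$-module, then $R\Gamma(\Gamma,\mathcal V)$ is represented by

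$$\mathcal V\longrightarrow\mathcal V^-\oplus\mathcal V^{\Sigma\cup\{2\}}\longrightarrow\mathcal V^\Sigma.\tag{3.1.1}$$

Here $\mathcal V^-=\ker(1+\tau_\infty)$, and the middle term consists of the cocycles of $\mathcal F$ with $t_\infty\in\mathcal V^-$. The maps are the coboundary and evaluation at the $R_p$.

The maximal pro-$2$ quotient of $G_{\mathbb Q_2}$ has three generators and one relation. Lift the images of the generators to $\gamma_1,\gamma_2,\gamma_3\in\mathcal F$. The relation then gives an element $R_2$ of $\ker(\mathcal F\to\Gamma)$, so

$$R_2=\lim\prod_iw_iR_{\nu_i}w_i^{-1},\qquad\nu_i\in\Sigma\cup\{\infty\}.\tag{3.1.2}$$

By compactness we may assume that $\lambda_p:=\lim\sum_{\nu_i=p}w_i$ exists in $\mathbb Z_2[[\mathcal F]]$. The sum of all the local invariants vanishes on $H^2(\Gamma,\mathbb F_2)$, so $\lambda_p$ has odd augmentation. Thus $\lambda_p$ is a unit.

### 3.2 Cocycles

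Let $n=d$ or $n=2d$, where $d$ is a product of distinct primes of $\Sigma$, and put $E=E_1$ or $E=E_2$ accordingly. Let $T$ be the $2$-adic Tate module of $E$, with action $\rho$ and Weil pairing $\langle\,,\rangle$, and set $V=T\otimes\mathbb Q$. Then $\rho_n=\rho\prod_{p\mid d}\chi_p$. We have $\rho_n\equiv1\bmod2$ and $\det\rho_n=\epsilon$.

Let $\xi$ be a cocycle of $\mathcal F$ for $\rho_n$ with $t_\infty\in T^-$, so that $\xi(R_\infty)=0$. A direct computation gives

$$\xi(R_p)=\begin{cases}(\rho_n(\sigma_p)-p)t_p&p\nmid d,\\2x_p&p\mid d,\end{cases}\qquad x_p:=\xi(\sigma_p)+\tfrac12(\rho_n(\sigma_p)-1)t_p.\tag{3.2.1}$$

Unless we say otherwise we take $t_p=0$ for $p\nmid d$. Then, modulo $2$,

$$x_p\equiv[-1,p]t_\infty+[2,p]t_2+\sum_{q\mid d}[q,p](t_q+t_p)+D_pt_p,\tag{3.2.2}$$

where $D_p:=\frac12(\rho(\sigma_p)-1)\bmod2$.

Since $\mathbb Q(E[4])=\mathbb Q(\zeta_8)$, the matrix $D_p$ depends only on $p\bmod 8$. Identify $T$ with $\mathbb Z_2[i]$. Up to adding scalars, $D_p$ is multiplication by $i$ for $p\equiv5$, and the projection onto $\mathbb F_2i$ for $p\equiv7$. So the $D_p$ generate $M_2(\mathbb F_2)$ as a unital algebra.

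We call the cocycles $w\mapsto\frac12(\rho_n(w)-1)t$, for $t\in T$, *constant*. They have $t_p=-t$ and $x_p=0$ for all $p\mid d$.

Now let $n\in\mathcal S$. Its *class* is its image in $\mathbb Q_2^\times/\mathbb Q_2^{\times2}$, which is $1$, $3$, $2$ or $10$. The matrices $\rho_n(\gamma_i)$ depend only on the class. Consider the cocycles of $G_{\mathbb Q_2}$ in $T$ whose cohomology class comes from $E_n(\mathbb Q_2)$. Their values on the $\gamma_i$ form a saturated submodule of $T^3$ of rank $3$. For each class fix a surjection $y:T^3\to\mathbb Z_2^3$ with this kernel. We apply $y$ to $\xi$ by way of $(\xi(\gamma_i))_i$.

Suppose that $d$ has distinct prime factors $p_0$ and $q_0$ with $q_0\equiv3\bmod8$. Impose $t_{p_0}=0$, and let $N=N(n)$ be the square matrix of the map

$$\big(t_\infty,t_2,(t_p)_{p\mid d,\,p\ne p_0}\big)\mapsto\big(y,(x_p)_{p\mid d,\,p\ne p_0}\big).$$

The *base* columns are $t_\infty,t_2$, and the base rows are $y$. For the classes $1$ and $2$ we also put $t_{q_0}$ and $x_{q_0}$ in the base. Write $N=\left(\begin{smallmatrix}N_{00}&N_{01}\\N_{10}&N_{11}\end{smallmatrix}\right)$, with the base first.

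**Lemma 3.2.1.** *The matrix $N_{00}$ is invertible over $\mathbb Z_2$.*

*Proof.* Modulo $2$ a cocycle is a triple of square classes with trivial product, the Kummer map being $(x-n,x,x+n)$. The condition $t_\infty\in T^-$ says that the third entry is positive. The condition $y\equiv0$ says that the triple lies in the image of $E_n(\mathbb Q_2)$. This image is generated by $(2,n,2n)$, $(-n,-1,n)$ and one further element. The latter is $(5,1,5)$ for odd $n$, from $x=\frac14$, and $(3,5,7)$ for even $n$, from $x=5$.

Let $G_0$ be the group of triples from $\langle-1,2\rangle$ that satisfy both conditions. By inspection $G_0$ is trivial for the classes $3$ and $10$, which settles these cases. It is $\langle(2,1,2),(-1,-1,1)\rangle$ for class $1$, and $\langle(2,2,1),(-2,-1,2)\rangle$ for class $2$.

In the last two cases $G_0$ maps isomorphically onto the unramified classes at $q_0$, because $-1$ and $2$ are non-residues there. An element of the kernel of $N_{00}$ modulo $2$ is orthogonal to $G_0$ at every place other than $q_0$, and hence also at $q_0$ by reciprocity. So it is unramified at $q_0$, and lies in $G_0$. Now $x_{q_0}\equiv0$ says that it is trivial at $q_0$, so it vanishes. ∎

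We define $\Pi:=-N_{00}^{-1}N_{01}$ and $S:=N_{11}+N_{10}\Pi$. Thus $S$ is the matrix of $(t_p)\mapsto(x_p)$ on the cocycles that are killed by the base rows, and $\det N=\det N_{00}\det S$.

### 3.3 Elliptic Units

Put $K=\mathbb Q(i)$ and $\mathcal O=\mathbb Z_2[i]$. The ray class field $K(2^\infty)$ has Galois group $\mathcal G\cong\mathbb Z_2^2$ over $K$, and contains the $2$-power torsion of $E$. Set $\Lambda=\mathcal O[[\mathcal G]]$, and let $\mathsf G$ be the Galois group of $K'=K(\sqrt p:p\in\Sigma)$ over $K$. Consider the perfect complex

$$C=R\Gamma\big(\mathcal O_K[1/2\Sigma],\Lambda[\mathsf G](1)\big).$$

Elliptic units give classes ${}_{\mathfrak a}\mathbf z\in H^1(C)$, and $\mathbf z:=(\mathrm N\mathfrak a-\sigma_{\mathfrak a})^{-1}{}_{\mathfrak a}\mathbf z$ is independent of $\mathfrak a$ [Ka, § 15]. We use two known results.

**Main conjecture** [JLK, Theorem 5.2], valid at every prime. For each character $\chi$ of $\mathsf G$, let $C_\chi$ be the corresponding specialization over $\Lambda$. Its $H^0$ vanishes, its $H^2$ is torsion and its $H^1$ has rank one. The image of $\mathbf z$ is a basis of $\det_\Lambda^{-1}C_\chi\subset H^1(C_\chi)\otimes\operatorname{Frac}\Lambda$. (Inverting the primes of $\Sigma$ multiplies both sides by the same Euler factors.)

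**Reciprocity law** [Ka, Proposition 15.9]. Twist $\mathbf z$ to a class in $H^1(K',V)$. Its dual exponential at $2$ is a fixed invariant differential times an element $\beta\in K'$. For all $d$ we have $\sum_{g\in\mathsf G}\chi_d(g)g\beta=L_\Sigma(E_n,1)/\Omega_0$. Here $\Omega_0$ is a fixed period of $E$, and $L_\Sigma$ omits the Euler factors at $\Sigma$.

**Proposition 3.3.1.** *The element $\mathbf z$ is a basis of $\det^{-1}_{\Lambda[\mathsf G]}C$.*

*Proof.* Write $\mathbf z$ as $u$ times a basis, with $u\in(\operatorname{Frac}\Lambda)[\mathsf G]$. By the main conjecture $\chi(u)\in\Lambda^\times$ for all $\chi$, so $u\in\Lambda[\frac12][\mathsf G]$.

Let $\mathfrak q$ be the kernel of $\Lambda[\mathsf G]\to\mathbb F_2[[\mathcal G]]$. It is the only prime over $(1+i)\Lambda$. The layers of $K(2^\infty)/K$ are $2$-extensions ramified at just one prime, and totally ramified there, so they have odd class number. Hence $H^2(C\otimes^L\mathbb F_2[[\mathcal G]])$ embeds in the sum of the local groups $\mathbb F_2[[\mathcal G/\mathcal G_{\mathfrak p}]]$. These are torsion, since no finite prime splits completely.

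So $C_{\mathfrak q}$ is a free module of rank one in degree $1$. For suitable $\mathfrak a$ the factor $\mathrm N\mathfrak a-\sigma_{\mathfrak a}$ is a unit at $\mathfrak q$, and therefore $u$ is integral at $\mathfrak q$. It follows that $u\in\Lambda[\mathsf G]$. This ring is local and $\chi(u)$ is a unit, so $u$ is a unit. ∎

### 3.4 Boxes

Let $X\to\infty$, and put $L=\log\log X$, $Z=\exp(L^3)$ and $\eta=L^{-2}$. Divide $(Z,\infty)$ into the intervals $(Z(1+\eta)^i,Z(1+\eta)^{i+1}]$. A *box* is a set

$$\mathcal B=\{n_0p_1\cdots p_r: p_i\in Y_i\}.$$

Here $n_0$ is square-free with no prime factor above $Z$, and $Y_1,\dots,Y_r$ are the sets of primes in $r$ distinct intervals. We call $1,\dots,r$ the *positions*. A position, or a prime in it, is *small* if its interval lies below $\exp((\log X)^{1/4})$, and *large* if its interval lies above $\exp((\log X)^{3/4})$.

A box is *regular* if it satisfies the following conditions.

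- It lies in $[1,X]$, and $r\le2L$.
- It has at least $L/5$ small and at least $L/5$ large positions.
- We have $\omega(n_0)\le\sqrt L$, and $n_0$ has distinct odd prime factors $p_0,q_0$ with $q_0\equiv3\bmod8$ and $q_0\le L$.

All but $o(X)$ square-free $n\le X$ lie in regular boxes. Indeed, $O(\eta X)$ of them have two primes in one interval, and $O(L\eta X)$ lie in a box with $r\le 2L$ that extends beyond $X$. The other conditions hold almost always by the Turán–Kubilius inequality.

From now on $\mathcal B$ is a regular box, $p_0$ and $q_0$ are fixed, and $\Sigma$ consists of the odd primes that divide members of $\mathcal B$. All estimates are uniform in $\mathcal B$. Call a prime $p$ *neutral* if $p\equiv1\bmod8$ and $[q_0,p]=0$.

**Proposition 3.4.1.** *Fix $h$. All but $o(\#\mathcal B)$ elements $n\in\mathcal B$ have the following property. Let $t^{(1)},\dots,t^{(j)}$, with $j\le h$, be linearly independent cocycles modulo $2$ with $t_{p_0}=0$. Suppose that they all satisfy $x_{p_i}\equiv0$ outside some set of at most $h$ positions. Then $(t^{(1)}_p,\dots,t_p^{(j)})$ takes each value in $(\mathbb F_2^2)^j$ at more than $h$ small neutral primes $p\mid n$, and at more than $h$ large ones.*

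*Proof.* Choose $n\in\mathcal B$ uniformly. Call the residues $p_i\bmod8$ and the symbols $[q,p_i]$, for $q\mid n_0$, the *unary data*. With probability $1-o(1)$ they satisfy two conditions.

(i) Each odd class modulo $8$ contains at least $cr$ of the $p_i$, and there are at least $cr$ small and $cr$ large neutral primes.

(ii) For each non-trivial $m$ in the group of square classes generated by $-1$, $2$ and the primes of $n_0$, we have $[m,p_i]=1$ for more than $h$ positions.

The first follows from the Siegel–Walfisz theorem. For the second, the prime number theorem for $\chi_m$ shows that $[m,p_i]=1$ with probability at least $\frac13$ at each large position. (An exceptional zero only increases this probability.) There are $2^{o(r)}$ values of $m$, so a union bound gives (ii).

Next we use the bilinear estimate [HB, Lemma 4]. For bounded coefficients supported on odd square-free integers $m\asymp M_1$ and $m'\asymp M_2$, it states that

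$$\sum\alpha_m\beta_{m'}\Big(\frac m{m'}\Big)\ll M_1M_2\min(M_1,M_2)^{-1/32}.$$

So any non-empty product of the symbols $(\frac{p_i}{p_{i'}})$ with $i<i'$, multiplied by the indicator of given unary data, has mean $O(Z^{-1/40})$. There are only $2^{O(r^2)}$ such functions. Up to an error $o(1)$ in total variation, we may therefore treat the $[p_i,p_{i'}]$ with $i<i'$ as uniform, and independent of each other and of the unary data. Fix unary data satisfying (i) and (ii).

Define $(Af)_p=\sum_q[q,p](f_q+f_p)$, where $p$ and $q$ run over the $p_i$. By quadratic reciprocity, $A$ is a fixed matrix plus a uniformly random symmetric bilinear form on $\mathbb F_2^r$ modulo constants. Suppose that $f_1,\dots,f_s$ are independent modulo constants. Then $Af_1,\dots,Af_s$ take prescribed values outside $h$ given positions with probability $O(2^{-sr})$.

We now bound the expected number of tuples $\mathbf t=(t^{(1)},\dots,t^{(j)})$ that violate the conclusion. After adding constant cocycles we may replace the condition $\mathbf t_{p_0}=0$ by $\mathbf t_{p_1}=0$, and the tuple stays independent. Let $\mathfrak R$ be the space of linear forms on $(\mathbb F_2^2)^j$ that vanish on every $\mathbf t_{p_i}$, and let $s$ be its codimension.

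Fix $\mathfrak R$, the exceptional positions, and the coordinates of $\mathbf t$ at $\infty$, $2$ and the primes of $n_0$. There are $2^{o(r)}$ choices for these. By (3.2.2) the equations become

$$(A\mathbf t)_p=(D_p+\kappa_p)\mathbf t_p+\beta_p,$$

where the scalars $\kappa_p$ and the vectors $\beta_p$ are fixed. There are at most $2^{sr}$ candidates for $\mathbf t$, and each is a solution with probability $O(2^{-sr})$. So it suffices to reduce the number of candidates by a factor $2^{-cr}$.

- Suppose that $\phi\in\mathfrak R$ but $\phi D\notin\mathfrak R$, where $D$ is one of the matrices $D_p$. Then $\phi(D\mathbf t_p)=\phi(\beta_p)$ is a non-trivial condition on $\mathbf t_p$ at $\gg r$ positions, by (i).
- Suppose that $\mathfrak R\neq0$ is stable under all the $D_p$, and hence under $M_2(\mathbb F_2)$. Then some non-zero combination of the $t^{(l)}$ vanishes at every $p_i$. Its equations contradict (ii), so there are no solutions.
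- Suppose that $\mathfrak R=0$. A violation means that $\mathbf t_p$ avoids some value at $\gg r$ positions, which gives the required saving.

So the expected number of violations is $o(1)$. ∎

### 3.5 Symbols

For $\psi_1,\dots,\psi_k\in\operatorname{Hom}(\mathcal F,\mathbb F_2)$, let $m(\,\cdot\,;\psi_1,\dots,\psi_k)$ be the continuous linear extension to $\mathbb Z_2[[\mathcal F]]$ of $g\mapsto\psi_1(g)\cdots\psi_k(g)$. For distinct primes of $\Sigma$ define

$$\mu(a,b,\ell_1,\dots,\ell_k):=m\big(\partial_b\sigma_a;[\ell_1],\dots,[\ell_k]\big)\in\mathbb F_2.\tag{3.5.1}$$

This is a sum of Milnor invariants modulo $2$. For $k=0$ it is the Legendre symbol $[b,a]$.

A *$k$-frame* is a tuple $U$ of $k+2$ distinct positions, of which the first is large and the others are small. We regard $\mu$ as a function on $Y_U:=\prod_{i\in U}Y_i$. A *cylinder intersection* in $Y_U$ is an intersection of sets, each defined by a condition that ignores one coordinate.

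**Proposition 3.5.1.** *Fix $k_0$. The $\tau_p$ and $\sigma_p$ can be chosen so that*

$$\Big|\sum_{\mathcal C}(-1)^\mu\Big|\ll Z^{-c}\,\#Y_U$$

*for all $1\le k\le k_0$, all $k$-frames $U$, and all cylinder intersections $\mathcal C\subset Y_U$.*

*Proof.* Partition the small tuples $(b,\ell_1,\dots,\ell_k)$ into $O(1)$ *cells*, according to the values of all $[\ell_i,b]$ and all $\mu(\ell_i,b,(\ell_l)_{l\in I})$ with $i\notin I$. A *cube* is a choice of two primes $b,b'$ or $\ell_i,\ell'_i$ in each small position.

Restrict to one cell, and apply the Cauchy–Schwarz inequality once in each small variable. This is the box norm inequality [Go]. It bounds the $2^{k+1}$-th power of the mean of $(-1)^\mu1_{\mathcal C}$ over that cell, extended by zero, by

$$\mathbb E_{\rm cubes}\ 1[\text{all vertices lie in one cell}]\cdot\big|\mathbb E_a(-1)^{\nu(a)}\big|.\tag{3.5.2}$$

Here $\nu(a)$ is the sum of $\mu(a,\cdot)$ over the vertices of the cube. Note that (3.5.2) does not involve $\mathcal C$. Cubes with a repeated prime contribute $O(Z^{-1/2})$, so we fix a cube with no repeated prime whose vertices lie in one cell.

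Put $\psi_i=[\ell_i]+[\ell_i']$. These characters define a map from $\mathcal F$ onto $\mathsf A=\mathbb F_2^k$. Let $\Phi:\mathcal F\to\mathbb F_2[\mathsf A]$ be the cocycle that takes the value $1$ on $\tau_b$ and $\tau_{b'}$, and $0$ on the other generators. By multilinearity, $\nu(a)$ is the coefficient of $(1,\dots,1)$ in $\Phi(\sigma_a)$.

We claim that $\Phi$ kills the relations. We have $\Phi(R_\infty)=0$ and

$$\Phi(R_p)=(1-\tau_p)\Phi(\sigma_p)+(\sigma_p-1-\tau_p-\dots-\tau_p^{p-1})\Phi(\tau_p).$$

For $p\in\{b,b'\}$ both $\tau_p$ and $\sigma_p$ act trivially, because $[\ell_i,b]$ is constant on the cell. So $\Phi(R_p)=1-p=0$.

For $p\in\{\ell_i,\ell_i'\}$ we need $\Phi(\sigma_p)$ to vanish in $\mathbb F_2[\mathsf A/\langle\tau_p\rangle]$. This is equivalent to $m(\partial_b\sigma_p+\partial_{b'}\sigma_p;(\psi_l)_{l\in I})=0$ for all $I$ with $i\notin I$. Each of these is a sum of an even number of values of $\mu$, and those values are equal on the cell. For all other $p$ the claim is clear.

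Thus $\Phi$ defines a surjection from $\Gamma$ onto $\mathsf W=\mathbb F_2[\mathsf A]\rtimes\mathsf A$. The corresponding field $F$ is unramified outside $2$ and the primes of the cube. So it has bounded degree, and $\log|\operatorname{disc}F|\ll(\log X)^{1/4}$.

The function $\nu$ need not be a class function on $\mathsf W$, so we choose Frobenius elements at random. Let $\mathcal F'$ be the subgroup generated by the $\tau_\nu$ other than those of the large primes. For each large $a$, conjugate $\tau_a$ and $\sigma_a$ by an independent Haar-random element of $\mathcal F'$. This gives another choice of the kind made in § 3.1. It changes neither the cells nor the maps to $\mathsf W$, since these kill all the large $\tau_a$.

The signs $(-1)^{\nu(a)}$ are now independent, with means $\varphi(\mathrm{Frob}_a)$ for a class function $\varphi$ on $\mathsf W$. The sum of all elements of $\mathsf A$, taken in $\mathbb F_2[\mathsf A]$, is central in $\mathsf W$ and lies in the commutator subgroup. Multiplication by it negates $\varphi$. So $\varphi$ is a bounded combination of irreducible characters $\vartheta$ of degree at least $2$.

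Since $\mathsf W$ is a $2$-group, its Artin $L$-functions are Hecke $L$-functions. The possible exceptional zero of $\zeta_F$ is simple, and $L(s,\vartheta)^2$ divides $\zeta_F$, so it is not a zero of $L(s,\vartheta)$. The prime number theorem [IK, Theorem 5.13] therefore has no exceptional term here. As $\log a\ge(\log X)^{3/4}$, it gives $\mathbb E_a\varphi(\mathrm{Frob}_a)\ll Z^{-1}$.

By independence, the expected value of (3.5.2) is $O(Z^{-1/2})$. There are $r^{O(1)}$ frames, so some choice makes (3.5.2) $O(Z^{-1/3})$ for all of them at once. ∎

## 4 Results

### 4.1 Determinants

We first express $\mathcal L(n)$ in terms of the matrix of § 3.2.

**Proposition 4.1.1.** *There is a unit $u\in\mathcal O[\mathsf G]$ such that, for all $n\in\mathcal B\cap\mathcal S$,*

$$\mathcal L(n)=\kappa\cdot\chi_d(u)\cdot d^{-3/2}\cdot\det\rho_n(\lambda_{p_0})^{-1}\cdot\det N(n).\tag{4.1.1}$$

*Here $\kappa\in\overline{\mathbb Q}_2^{\,\times}$ depends only on the class of $n$.*

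*Proof.* Twist and specialize Proposition 3.3.1, so that $\mathbf z$ gives a basis for the inverse determinant of the cohomology of $T\otimes_{\mathcal O}\mathcal O[\mathsf G]$ over $K$. By Shapiro's lemma this cohomology is computed by (3.1.1), with $\mathcal V=\operatorname{Ind}_K^{\mathbb Q}T\otimes_{\mathcal O}\mathcal O[\mathsf G]$. So our basis is the standard one times a unit $u\in\mathcal O[\mathsf G]$.

Now apply $\chi_d$ and invert $2$. Then $\operatorname{Ind}_K^{\mathbb Q}T$ becomes $V\otimes\mathbb Q_2(i)$. Changing to a basis of $T$ alters the standard basis of the determinant only by an absolute constant, because the copies of $\mathcal V$ in (3.1.1) cancel in the Euler characteristic.

Let $\ell$ be the dual exponential at $2$, extended from the local cocycles to a linear form on $V^3$. It depends only on the class of $n$. The coboundary map followed by $\xi\mapsto t_{p_0}$ is multiplication by $-2$. So the reciprocity law gives

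$$L_\Sigma(E_n,1)/\Omega_0=\kappa_1\,\chi_d(u)\det\big[(\xi(R_p))_{p\in\Sigma},\ \ell\big].$$

The determinant is taken on the cocycles with $t_{p_0}=0$, where for the moment $t_p$ is unrestricted for $p\nmid d$. The constants $\kappa_i$ depend only on the class. The order of the primes is immaterial, as each contributes a block of even size.

By (3.2.1) a prime $p\nmid d$ contributes the factor $\det(\rho_n(\sigma_p)-p)$. This is $p^2$ times the factor by which $L_\Sigma(E_n,1)$ differs from $L(E_n,1)$ at $p$. A prime $p\mid d$ contributes $4$ when we pass from $\xi(R_p)$ to $x_p$.

We have $c_p(E_n)=4$ for $p\mid d$, and $\Omega(E_n)=\Omega(E)/\sqrt d$. After absorbing $\prod_{p\in\Sigma}p^2$ in $u$ we obtain

$$\mathcal L(n)=\kappa_2\,\chi_d(u)\,d^{-3/2}\det\big[(x_p)_{p\mid d},\ \ell\big].$$

Finally, (3.1.2) gives

$$\xi(R_2)=2\sum_{p\mid d}\rho_n(\lambda_p)x_p.\tag{4.1.2}$$

So replacing $x_{p_0}$ by $\frac12\xi(R_2)$ multiplies the determinant by $\det\rho_n(\lambda_{p_0})$. The pair $(\xi(R_2),\ell)$ has the same kernel on $V^3$ as $y$. It therefore differs from $y$ by an invertible matrix that depends only on the class. ∎

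In particular, $v_2(\det S)-v_2(\mathcal L(n))$ depends only on the class of $n$.

### 4.2 Pfaffians

Next we make $S$ alternating. Let $\mathcal P$ be the set of primes that index the blocks of $S$, and let $J$ be the block diagonal matrix of the Weil pairing on $T^{\mathcal P}$.

**Proposition 4.2.1.** *There are elements $P_{p\nu},Q_{pq}\in\mathbb Z_2[[\mathcal F]]$, independent of $n$, with the following property. Let $P$ and $Q$ have the blocks $\rho_n(P_{pq})$ and $\rho_n(Q_{pq})$ for $p,q\in\mathcal P$. Let $P^0$ have the blocks $\rho_n(P_{p\nu})$ for $\nu$ in the base. Put*

$$\Xi=P+P^0\Pi+QS,\qquad\Theta=\operatorname{diag}(\epsilon(\lambda_p))+2\Xi.$$

*Then $M:=\Theta^{\rm t}JS$ is alternating.*

*Proof.* Give $\mathcal H=T\times\mathbb Z_2$ the product $(t,z)(t',z')=(t+t',z+z'+\langle t,t'\rangle)$. Let $g\in\mathrm{GL}(T)$ act on it by $(t,z)\mapsto(gt,\det(g)z)$.

Let $\xi$ be a cocycle with $t_{p_0}=0$ that is killed by the base rows. Lift $(\xi,\rho_n)$ to a homomorphism $\phi:\mathcal F\to\mathcal H\rtimes\mathrm{GL}(T)$ by taking $z=0$ on the generators. Then $\phi(R_\infty)=1$, and $\phi(R_p)=1$ for $p\nmid d$. For $p\mid d$ we have $\rho_n(\tau_p)=-1$ and $\epsilon(\sigma_p)=p$, and multiplying out gives

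$$\phi(R_p)=(2x_p,\ 2\langle t_p,x_p\rangle).$$

Hence, writing $w$ for $\rho_n(w)$,

$$\phi(wR_pw^{-1})=\big(2wx_p,\ 2\epsilon(w)\langle t_p,x_p\rangle+4\langle\xi(w),wx_p\rangle\big).$$

Since $y(\xi)=0$, the cocycle $\xi$ restricts to a true cocycle at $2$ that comes from $E_n(\mathbb Q_2)$. So $\xi(R_2)=0$. The second coordinate of $\phi(R_2)$ is, up to a unit, the local cup product $\xi\cup\xi\in H^2(\mathbb Q_2,\mathbb Z_2(1))=\mathbb Z_2$. It vanishes because the Kummer image is isotropic.

Now evaluate $\phi$ on (3.1.2) and divide the second coordinate by $2$. We obtain

$$\sum_{p\mid d}\Big\langle\epsilon(\lambda_p)t_p+2\sum_\nu\rho_n(P_{p\nu})t_\nu+2\sum_{q\mid d}\rho_n(Q_{pq})x_q,\ x_p\Big\rangle=0.$$

Here, with $w^*=\epsilon(w)w^{-1}$ and after passing to a subsequence,

$$P_{p\nu}=\lim\sum_{\nu_i=p}w_i^*\,\partial_\nu w_i,\qquad Q_{pq}=\lim\sum_{i<i',\ \nu_i=q,\ \nu_{i'}=p}w_{i'}^*w_i.$$

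By (4.1.2) we have $x_{p_0}=-\sum_{p\in\mathcal P}\rho_n(\lambda_{p_0}^{-1}\lambda_p)x_p$. Substitute this and use $t_{p_0}=0$. The effect is to remove the index $p_0$, and to modify $P_{p\nu}$ and $Q_{pq}$ by elements independent of $n$. The identity now reads $\langle\Theta t,St\rangle=0$ for all $t\in T^{\mathcal P}$. ∎

Note that $\Theta\equiv1\bmod2$, so $\det M=\det\Theta\det S$ is a unit times $\det S$.

Suppose that $\mathcal L(n)\ne0$. Let $e=e(n)$ be the least integer such that $2^eM^{-1}$ is integral, and put $H=2^eM^{-1}\bmod2$. This is a non-zero alternating matrix. For distinct $p,q\in\mathcal P$, let $g_{pq}$ be the sum of the two off-diagonal entries of the block $H_{pq}$.

We say that a $k$-frame $U$ is *admissible* for $n$ if the primes $a,b,\ell_1,\dots,\ell_k$ of $n$ in its positions are neutral, $g_{ab}=1$, and $g_{pq}=0$ for every other pair of these primes.

We now define the data that will be held constant. Fix a $k$-frame $U$ with $k\geq2$, and fix the primes in all the other positions, so that $n$ ranges over $Y_U$. Rows and columns are labelled by positions. Choose a base point $o\in Y_U$. Each $n$ spans a cube with $o$, whose vertices take every coordinate from either $n$ or $o$. The *type* of $n$ consists of the following.

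1. The values at all vertices other than $n$ of $\mu$, and, modulo $2^{k+2}$, of $\chi_d(u)$ and the matrices $\rho_n(\alpha)$. Here $\alpha$ is any of $\lambda_{p_0}$, $\partial_\nu\gamma_i$, $\partial_\nu\sigma_p$, $P_{p\nu}$, $Q_{pq}$, with $p,q\mid d$ and $\nu$ equal to $\infty$, $2$ or a prime of $d$.
2. The symbols $[q,p]$ for $p,q\mid d$, and the residues modulo $2^{k+3}$ of $p$, $\sqrt p$, $\rho(\sigma_p)$ and $\epsilon(\lambda_p)$ for $p\mid d$.

Every item ignores some coordinate of $n$. So the points of a given type form a cylinder intersection. There are $2^{O(r^2)}$ types.

**Proposition 4.2.2.** *Let $n\in\mathcal S$ satisfy $\mathcal L(n)\neq0$ and $e=e(n)\le k-2$, and let $n'$ have the same type as $n$. Then $n'$ has the same $e$ and $H$ as $n$. If $U$ is admissible for $n$ then*

$$\frac{\mathcal L(n')}{\mathcal L(n)}\equiv1+2^{k-e+1}\big(\mu(n')-\mu(n)\big)\bmod2^{k-e+2}.\tag{4.2.1}$$

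*Proof.* Write $\delta f=f(n')-f(n)$, and write $\Delta f(n)$ for the alternating sum of $f$ over the cube of $n$. For each function $f$ in item 1 we have $\delta f\equiv\Delta f(n')-\Delta f(n)$ modulo $2^{k+2}$ (modulo $2$ in the case of $\mu$).

For $g\in\mathcal F$ we have $\rho_n(g)=\rho(g)\prod_{p\mid d}\chi_p(g)$ with $\rho(g)\equiv1\bmod2$. Differencing in one position replaces a factor $\chi_p(g)$ by

$$\chi_p(g)-\chi_{p'}(g)\equiv2\big([p](g)+[p'](g)\big)\bmod4.$$

So if the subscripts of $\alpha$ involve exactly $s$ positions of $U$, then

$$\delta\rho_n(\alpha)\equiv0\bmod2^{k+2-s}.\tag{4.2.2}$$

For $s=2$, moreover, $\delta\rho_n(\alpha)$ is $2^k$ times a scalar modulo $2^{k+1}$. For $\alpha=\partial_b\sigma_a$ this scalar is $\delta\mu$, by (3.5.1).

In the same way $\delta\chi_d(u)\equiv0\bmod2^{k+2}$. By item 2 the class of $n$ does not change, and $d^{-3/2}$, the $\epsilon(\lambda_p)$ and the terms $\frac12(\rho_n(\sigma_p)-1)$ of (3.2.1) do not change modulo $2^{k+2}$.

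Call a block matrix *special* if, modulo $2^{k+1}$, its blocks are $2^k$ times scalars, and they vanish unless their row and column are distinct positions of $U$. By (4.2.2),

$$\delta N_{00}\equiv0\bmod2^{k+2},\qquad\delta N_{01},\ \delta N_{10},\ \delta\Pi,\ \delta P^0\equiv0\bmod2^{k+1},$$

and $\delta N_{11}$, $\delta P$ and $\delta Q$ are special. Hence, modulo $2^{k+1}$,

$$\delta S\equiv\delta N_{11},\qquad\delta\Xi\equiv\delta P+(\delta Q)S+Q\,\delta S,\qquad\delta M\equiv J\,\delta S.$$

In particular $M^{-1}\delta M\equiv0\bmod2^{k-e}$, so $e$ and $H$ are unchanged.

Now let $U$ be admissible. We claim that $\operatorname{tr}\delta\Xi\equiv0\bmod2^{k+1}$. The diagonal blocks of $\delta P$ vanish to this modulus. The blocks of $Q$ are scalar modulo $2$. So are the blocks $S_{pq}$ for distinct neutral $p$ and $q$, since by (3.2.2) the rows of $N_{10}$ at a neutral prime vanish modulo $2$. A scalar $2\times2$ matrix has even trace, and the claim follows.

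As $\Theta\equiv1\bmod 2$ and $\delta\Theta\equiv2\,\delta\Xi\bmod2^{k+2}$, the claim shows that $\det\Theta$ is unchanged modulo $2^{k+2}$. So are all the other unit factors that relate $\mathcal L(n)$ to $\det M$ in (4.1.1). Since $2(k-e)\ge k-e+2$, we obtain

$$\frac{\mathcal L(n')}{\mathcal L(n)}\equiv\det(1+M^{-1}\delta M)\equiv1+\operatorname{tr}(M^{-1}\delta M)\bmod2^{k-e+2}.$$

Both $M^{-1}$ and $\delta M$ are alternating, so the trace is twice a sum over the entries above the diagonal. Let $2^km_{pq}$ be the scalar in the block $(p,q)$ of $\delta S$. Then

$$\operatorname{tr}(M^{-1}\delta M)\equiv2^{k-e+1}\sum_{\{p,q\}}g_{pq}m_{pq}\bmod2^{k-e+2},$$

where the sum is over the pairs of primes in the positions of $U$. By admissibility the sum is $m_{ab}=\delta\mu$. ∎

### 4.3 Equidistribution

We can now prove that the unit part of $\mathcal L(n)$ is equidistributed for each fixed valuation. Write $\mathcal S(X)=\mathcal S\cap[1,X]$.

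**Theorem 4.3.1.** *Let $v\ge0$, $j\ge3$ and $w\equiv1\bmod8$. Then*

$$\#\{n\in\mathcal S(X):\mathcal L(n)\equiv2^vw\bmod2^{v+j}\}=2^{3-j}\,\#\{n\in\mathcal S(X):v_2(\mathcal L(n))=v\}+o(X).$$

The remaining ingredient is the existence of admissible frames.

**Lemma 4.3.2.** *Fix $v$ and $k$. All but $o(\#\mathcal B)$ of the $n\in\mathcal B\cap\mathcal S$ with $v_2(\mathcal L(n))=v$ have an admissible $k$-frame.*

*Proof.* We apply Proposition 3.4.1 with $h$ large in terms of $v$ and $k$. A vector in $(T/2)^{\mathcal P}$ extends uniquely to a cocycle modulo $2$ that has $t_{p_0}=0$ and is killed by the base rows. Also $JSH\equiv2^e\bmod2$.

Suppose that $e=0$. Then the columns of $H$ are independent, and the two columns at a prime $q$ satisfy $x_p\equiv0$ for all $p\in\mathcal P$ other than $q$. So we can choose small neutral primes $b,\ell_1,\dots,\ell_k$, one after another, such that the blocks of $H$ between any two of them vanish. We can then choose a large neutral prime $a$ with $H_{a\ell_i}=0$ for all $i$ and $H_{ab}=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$.

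Suppose that $e>0$. Then the columns of $H$ lie in the kernel of $S$ modulo $2$, which has dimension at most $v+O(1)$. As $H$ is alternating and non-zero, we can write

$$H=\sum_{l=1}^s(f_l\otimes f_l'+f_l'\otimes f_l)$$

with $s\ge1$ and with independent kernel vectors $f_l,f_l'$. Choose small neutral primes $\ell_1,\dots,\ell_k$ at which all these vectors vanish. Choose a small neutral $b$ at which $f_1=(1,0)$ and the others vanish. Choose a large neutral $a$ at which $f_1'=(0,1)$ and the others vanish.

In both cases the resulting frame is admissible. ∎

*Proof of Theorem 4.3.1.* The case $j=3$ holds because $\mathcal L(n)$ is a square. By induction it suffices to show, for $j\ge3$ and a regular box $\mathcal B$, that the set

$$\mathcal A=\{n\in\mathcal B\cap\mathcal S:\mathcal L(n)\equiv2^vw\bmod2^{v+j}\}$$

is divided evenly, up to $o(\#\mathcal B)$, between the two possible residues of $\mathcal L(n)$ modulo $2^{v+j+1}$.

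On $\mathcal A$ we have $e(n)\le v+O(1)$. Choose the generators as in Proposition 3.5.1, with $k_0$ large in terms of $v$ and $j$. Fix a value of $e$ and put $k=j+e-1$, so that $e\le k-2$. Order the $k$-frames, and let $\mathcal A_{e,U}$ consist of the $n\in\mathcal A$ with $e(n)=e$ whose first admissible $k$-frame is $U$. By Lemma 4.3.2 these disjoint sets cover all but $o(\#\mathcal B)$ elements of $\mathcal A$.

Fix $e$, $U$ and the primes outside $U$. The type of $n$ determines which of its primes are neutral. By Proposition 4.2.2, on a type that meets $\mathcal A_{e,U}$ the quantities $e$, $H$ and $\mathcal L(n)\bmod2^{v+j}$ are also constant. So $\mathcal A_{e,U}$ is a union of types.

On each of these types, (4.2.1) shows that the two residues modulo $2^{v+j+1}$ correspond to the two values of $\mu$. By Proposition 3.5.1 the imbalance on one type is $O(Z^{-c}\#Y_U)$. Summing over the types, the primes outside $U$, the frames and the values of $e$, we find that the total imbalance is

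$$\ll r^{O(1)}\,2^{O(r^2)}\,Z^{-c}\,\#\mathcal B.$$

This is $o(\#\mathcal B)$, because $r\le2L$ and $Z=\exp(L^3)$. ∎

### 4.4 Congruent Numbers

To remove the condition on the valuation we use two known results.

The first is [BT]: we have $\mathcal L(n)\ne0$ for almost all $n\in\mathcal S$.

The second is [Sm, Theorem 1.5], which applies to $E_1$ because it has full rational $2$-torsion and no rational cyclic $4$-isogeny. It states that the sequence of $2^k$-Selmer ranks of the twists has a limiting distribution, given by a Markov chain that almost surely stabilizes at $0$ or $1$. Together these imply that the upper density of $\{n\in\mathcal S:v_2(\mathcal L(n))>v\}$ tends to $0$ as $v\to\infty$.

**Theorem 4.4.1.** *The group $\text{Ш}(E_n)$ is finite for almost all $n\in\mathcal S$, and the following hold.*

1. *For $j\ge3$ and $w\equiv1\bmod8$, the $n\in\mathcal S$ with $\#\text{Ш}(E_n)^{\rm odd}\equiv w\bmod2^j$ have relative density $2^{3-j}$.*
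2. *For every $B$, the $n\in\mathcal S$ with $\#\text{Ш}(E_n)^{\rm odd}\le B$ have density zero.*

*Proof.* Finiteness is the known statement recalled in § 1.1. For the first part, sum Theorem 4.3.1 over $v\le v_0$ and let $v_0\to\infty$. The set in the second part then has relative upper density at most $2^{3-j}B$ for every $j$, and so has density zero. ∎

**Corollary 4.4.2.** *For almost all $n\in\mathcal S$ there is a curve of genus one with Jacobian $E_n$ that has points over every completion of $\mathbb Q$, but has no point over any number field of $2$-power degree. For at least half of the $n\in\mathcal S$, some prime congruent to $\pm3$ modulo $8$ divides $\#\text{Ш}(E_n)$.*

*Proof.* For the first claim take a non-trivial element of $\text{Ш}(E_n)$ of odd order. Its order divides the degree of any field over which it has a point. For the second claim take $j=4$ and $w=9$ in Theorem 4.4.1. ∎

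We conclude by returning to moonshine. Let $W=\bigoplus_DW_D$ be the $M_{11}$-module of [CDM, Proposition 4.2.7], and let $m_{55}(W_D)$ be the multiplicity in $W_D$ of the irreducible representation of dimension $55$.

**Corollary 4.4.3.** *For every $B$, and for almost all square-free $n\equiv3\bmod24$, the integer $m_{55}(W_{-n})$ is non-zero and its odd part exceeds $B$ in absolute value.*

*Proof.* For these $n$, the proof of [CDM, Theorem 4.3.1] identifies $m_{55}(W_{-n})$ with Tunnell's coefficient $a(n)$, up to sign and a power of $2$. Tunnell's formula [Tu, Theorem 3] gives $a(n)^2=4^{\omega(n)}\mathcal L(n)$. These $n$ have positive density in $\mathcal S$, so Theorem 4.4.1 applies. ∎

## References

[BF] A. Burungale and M. Flach, *The conjecture of Birch and Swinnerton-Dyer for certain elliptic curves with complex multiplication*, Camb. J. Math. 12 (2024); arXiv:2206.09874.

[BG] D. Burns and C. Greither, *On the equivariant Tamagawa number conjecture for Tate motives*, Invent. Math. 153 (2003).

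[BKLPR] M. Bhargava, D. Kane, H. Lenstra, B. Poonen and E. Rains, *Modeling the distribution of ranks, Selmer groups, and Shafarevich–Tate groups of elliptic curves*, Camb. J. Math. 3 (2015).

[BT] A. Burungale and Y. Tian, *The even parity Goldfeld conjecture: congruent number elliptic curves*, J. Number Theory 230 (2022).

[CDM] M. C. N. Cheng, J. F. R. Duncan and M. H. Mertens, *Class numbers, congruent numbers and umbral moonshine*, arXiv:2306.16414.

[Go] W. T. Gowers, *Hypergraph regularity and the multidimensional Szemerédi theorem*, Ann. of Math. 166 (2007).

[HB] D. R. Heath-Brown, *The size of Selmer groups for the congruent number problem*, Invent. Math. 111 (1993); part II, Invent. Math. 118 (1994). Lemma 4 is in the first part.

[Hu] S. Hua, *Extreme central $L$-values of almost prime quadratic twists of elliptic curves II*, arXiv:2611.17848.

[IK] H. Iwaniec and E. Kowalski, *Analytic Number Theory*, Amer. Math. Soc., 2004.

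[JLK] J. Johnson-Leung and G. Kings, *On the equivariant main conjecture for imaginary quadratic fields*, J. Reine Angew. Math. 653 (2011); arXiv:0804.2828.

[Ka] K. Kato, *$p$-adic Hodge theory and values of zeta functions of modular forms*, Astérisque 295 (2004).

[Ko] H. Koch, *Galois Theory of $p$-Extensions*, Springer, 2002.

[Mo] M. Morishita, *Knots and Primes*, Springer, 2012.

[NSW] J. Neukirch, A. Schmidt and K. Wingberg, *Cohomology of Number Fields*, 2nd ed., Springer, 2008.

[OA] OpenAI, *Goldfeld's analytic density conjecture and the 2-converse for elliptic curves*, and *Exact Birch–Swinnerton-Dyer formula from low Selmer corank*, preprints, 2026.

[RS1] M. Radziwiłł and K. Soundararajan, *Moments and distribution of central $L$-values of quadratic twists of elliptic curves*, Invent. Math. 202 (2015).

[RS2] M. Radziwiłł and K. Soundararajan, *Conditional lower bounds on the distribution of central values in families of $L$-functions*, arXiv:2308.00169.

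[Ru] K. Rubin, *The "main conjectures" of Iwasawa theory for imaginary quadratic fields*, Invent. Math. 103 (1991).

[SD] P. Swinnerton-Dyer, *The effect of twisting on the 2-Selmer group*, Math. Proc. Cambridge Philos. Soc. 145 (2008).

[Sm] A. Smith, *The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I*, arXiv:2207.05674, and its sequel; see also arXiv:1702.02325.

[Tu] J. B. Tunnell, *A classical Diophantine problem and modular forms of weight 3/2*, Invent. Math. 72 (1983).

[Zh] C. Zhao, *A criterion for elliptic curves with lowest 2-power in $L(1)$*, Math. Proc. Cambridge Philos. Soc. 121 (1997).
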